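# Fourier inversion on Efetov's symmetric superspaces of arbitrary rank, with all Efetov–Wegner terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Fourier inversion theorem on Efetov's sigma-model spaces for β = 1, 2, 4 and any number of replicas. The Plancherel measure is explicit, including all its boundary terms. We deduce all Efetov–Wegner terms for the singular value decomposition of real, complex and quaternion supermatrices. We also obtain exact formulas for all moments of the conductance of a disordered wire in the Dorokhov–Mello–Pereyra–Kumar (DMPK) model, at every length.

## 1. Introduction

In polar coordinates a Berezin integral acquires boundary contributions, the Efetov–Wegner terms. Kieburg [1] found all of them for Hermitian supermatrices and deduced the completeness relation for supermatrix Bessel functions. That case is flat and has β = 2, and the derivation rests on determinantal structures. He asked for analogous results in other classes, naming complex supermatrices.

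The central spaces of the supersymmetry method are curved. They are Efetov's spaces [2], one for each β and each number n of replicas. Their harmonic analysis governs localization in disordered wires.

**Previous results.** To my knowledge, the state of the art is as follows.

- Fourier inversion was proved for the hyperbolic superplane by Zirnbauer [3], and for all super-hyperboloids by Alldridge and Palzer [4]. These spaces have rank one. The paper [4] names the mixture of compact and noncompact factors as an obstacle in higher rank.
- For Efetov's spaces with n = 1, the expansion was obtained in the physics literature [5, 6], with a correction for β = 4 in [7]. It gave the mean and variance of the conductance. See [8] for a low-rank computation in another class.
- For β = 2 the DMPK equation is solved by determinants [9]. For β = 1, 4 the joint density of the M transmission eigenvalues is an M-fold integral of spherical functions of rank M [10].
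- For complex supermatrices, the Jacobian and the angular integral are computed in [11]. General boundary-term formulas exist [12], but a full explicit evaluation was available only in the Hermitian case, as noted in [13].

**New results.** Theorem 1 proves Fourier inversion for all n and β = 1, 2, 4. Theorem 2 answers Kieburg's question for square real, complex and quaternion supermatrices of superdimension zero, with arbitrary Schwartz integrands. Theorem 3 gives every moment of the transmission eigenvalues through integrals whose dimension is bounded independently of M. This is new for β = 1, 4. The sigma-model spaces of the other seven symmetry classes are not treated.

**Method.** As in [1], we compare a supersymmetric object with an ordinary integral. In place of determinants we use analytic continuation in the superdimension, and the boundary terms appear as residues. Residue calculus of this kind is due to Neretin [14] and van Diejen–Stokman [15]. The role of boxes of content zero appears in Okounkov [16]. Minors serve as plane waves in [17].

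Throughout, a factor containing ± denotes the product over both signs.

## 2. Results

### 2.1 The spaces

Let θ = β/2 and 𝔽 = ℝ, ℂ, ℍ for β = 1, 2, 4. An *𝔽-superspace* is a complex super vector space V with a nondegenerate even supersymmetric bilinear form and an even action of the real algebra 𝔽, in which imaginary units are antisymmetric.

Parity reversal turns V into an $\mathbb F^\vee$-superspace $V^\vee$, where $\mathbb F^\vee=\mathbb H,\mathbb C,\mathbb R$ and $\theta^\vee=1/\theta$. For ℝ, reverse the parity and tensor with the symplectic space ℂ². For ℍ, invert this construction. For ℂ, write $V=U\oplus U^*$ and reverse the parity of U. This identifies $\mathrm{End}_{\mathbb F}V$ with $\mathrm{End}_{\mathbb F^\vee}V^\vee$, respects transposition, and multiplies supertraces by −1/θ.

Let $V=V_+\oplus V_-$ with $V_+\cong V_-$, and let Λ act as 1 on $V_+$ and as −1 on $V_-$. Fix Euclidean real forms of the even parts of these summands and of their duals, of dimensions d over 𝔽 and $d^\vee$ over $\mathbb F^\vee$. Put
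$$s=\tfrac12\operatorname{sdim}V_+=\theta d-d^\vee,$$
$$\mathfrak p=\{Y\in \mathrm{End}_{\mathbb F}V: Y^t=Y,\ Y\Lambda=-\Lambda Y\},\qquad X=\{Q\in \mathrm{End}_{\mathbb F}V:Q^t=Q,\ Q\Lambda Q=\Lambda\}.$$
The body of 𝔭 is taken to consist of the matrices $Y_B\oplus \mathrm iY_F$ with $Y_B,Y_F$ real. The body of X consists of their exponentials $Q_B\oplus Q_F$. Thus $Q_B$ is positive and $Q_F$ is unitary.

The space X = G/K is symmetric, with action $Q\mapsto gQg^t$ and base point o = 1. The form $(Y,Y)=\operatorname{Str}Y^2/(2\beta)$ defines its Laplacian Δ and its invariant Berezin measure. We normalize the measure by $\int_{\mathfrak p}e^{-(Y,Y)}dY=1$.

*Efetov's space* with n replicas is the case s = 0, with d = 2n, n, n for β = 1, 2, 4. Efetov's matrix is QΛ. In this case sdim 𝔭 = 0.

### 2.2 Spherical functions

Give each unit supersphere the measure $\delta(\langle\xi,\xi\rangle-1)d\xi$, where $\int e^{-\langle\xi,\xi\rangle}d\xi=1$. For unit vectors $\xi\in V_+$ and $\eta\in V_-$, put
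$$e=(\xi+\eta)/\sqrt2,\qquad m=\langle e,Qe\rangle,\qquad V'=(\mathbb F\xi\oplus\mathbb F\eta)^\perp .$$
Let $\Pi_e$ be the orthogonal projection onto 𝔽e. Let Q′ be the compression of $Q-Q\Pi_eQ/m$ to V′. Block inversion and $Q^{-1}=\Lambda Q\Lambda$ show that $Q'\in X(V')$. The space V′ has parameter s − θ.

Now let s = 0. For an integer a ≥ 0, set
$$b=\lfloor\theta a\rfloor,\qquad \delta=\theta a-b,\qquad \Sigma_a=\{(\nu,l):\nu\in\mathbb R^a,\ l\in\mathbb Z^b,\ l_1\ge\dots\ge l_b\ge0\}.$$
We regard λ = (ν, l) as a generalized Young diagram. Its first a rows have lengths $\lambda_i=\mathrm i\nu_i+\theta(i-1)+\frac12$. Below them lies the ordinary diagram κ with column lengths $l_j$.

For a ≤ d, perform the step Q ↦ Q′ a times, obtaining $e_i$ and $m_i$. Then pass to the dual space and perform it b more times, obtaining $\tilde e_j$ and $\tilde m_j$. The choices of unit vectors form a compact supermanifold $\mathfrak F_a$. Give it the iterated sphere measure multiplied by $\prod_{j=1}^b\Gamma(a-\frac{j-1}{\theta})^2$, and define
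$$\varphi_\lambda(Q)=\int_{\mathfrak F_a}\prod_{i\le a}m_i^{\lambda_i}\prod_{j\le b}\tilde m_j^{\,l_j}.\tag{1}$$

Put $y_j^0=a-\frac12-\frac{j-1}\theta$ and $y_j=y_j^0+l_j$. Lemma 2 shows that $\varphi_\lambda$ is real analytic on all of X and satisfies $\Delta\varphi_\lambda=-E(\lambda)\varphi_\lambda$, where
$$E(\lambda)=\sum_{i\le a}\Big(\nu_i^2+\big(\theta(i-1)+\tfrac12\big)^2\Big)+\theta\sum_{j\le b}\big(y_j^2-(y_j^0)^2\big).$$

### 2.3 The inversion theorem

Define
$$q(x)=\frac{\Gamma(\theta\pm x)}{\Gamma(\pm x)},\qquad \omega(\nu)=\nu\tanh(\pi\nu)\left|\frac{\Gamma(\theta-\frac12-\delta+\mathrm i\nu)}{\Gamma(\frac12+\delta+\mathrm i\nu)}\right|^2,$$
$$C_a=\prod_{i=0}^{a-1}\frac{\Gamma(\theta)\,\Gamma(1+2\theta i)\,\Gamma(1+\theta+2\theta i)}{\Gamma(1+\theta i)^2}.$$
The discrete weight D(y) is as follows.

- For β = 1, $D=\prod_jy_j(y_j^2-\frac14)\big[(y_j^2-\frac14)(y_j^2-\frac94)\big]^{2\delta}\prod_{j<k}\big[(y_j\pm y_k)^2\big]\big[(y_j\pm y_k)^2-1\big]$.
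- For β = 2, $D=\prod_jy_j\prod_{j<k}(y_j^2-y_k^2)^2$.
- For β = 4, $D=\prod_{j<k}(y_j^2-y_k^2)$, multiplied by ½ if $y_b=0$.

Using counting measure in l, define a positive measure on $\Sigma_a$ by
$$d\sigma_a=\frac{C_a}{a!}\,\frac{D(y)}{D(y^0)}\,\frac{\prod_i\omega(\nu_i)\prod_{i<k}q(\mathrm i\nu_i\pm\mathrm i\nu_k)}{\prod_{i,j}\big[\nu_i^2+(\theta y_j\pm\frac{\theta-1}2)^2\big]}\,d\nu.\tag{2}$$
The denominators are bounded away from zero, so $\sigma_a$ has polynomial growth.

**Theorem 1.** *Let X be Efetov's space with any n ≥ 1 and β ∈ {1, 2, 4}. For a smooth compactly supported superfunction f, put $\hat f(\lambda)=\int_Xf\varphi_\lambda$. Then*
$$f(o)=\sum_{a=0}^d\int_{\Sigma_a}\hat f(\lambda)\,d\sigma_a(\lambda),$$
*with absolute convergence. Consequently*
$$\mathcal H_t=\sum_{a=0}^d\int_{\Sigma_a} e^{-tE(\lambda)}\varphi_\lambda\,d\sigma_a(\lambda)$$
*is a fundamental solution of the heat equation on X.*

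The function f need not be K-invariant. Translating by G therefore gives the inversion formula at every point. The term a = d is the principal series, and the terms a < d are the spectral Efetov–Wegner terms. The term a = 0 is $\int_Xf$. For n = β = 1, the term a = 1 is the subsidiary series of [5, 6].

### 2.4 Polar coordinates for supermatrices

The space $\mathfrak p\cong\mathrm{Hom}_{\mathbb F}(V_-,V_+)$ consists of real, complex or quaternion supermatrices. Given a frame in $\mathfrak F_a$, the element
$$\Xi=\sum_i\nu_i(\Pi_{e_i}-\Pi_{\Lambda e_i})+\mathrm i\theta\sum_jy_j(\Pi_{\tilde e_j}-\Pi_{\Lambda\tilde e_j})$$
has singular values $\nu_i$, $\mathrm i\theta y_j$ and zeros.

**Theorem 2.** *Let s = 0. For every Schwartz superfunction f on 𝔭,*
$$\int_{\mathfrak p}f=\sum_{\substack{0\le a\le d\\ \theta a\in\mathbb Z}}\frac{C_a}{a!\,D(y^0)}\int_{\mathbb R^a}d\nu\int_{y_1>\dots>y_b>0}dy\;J_a(\nu,y)\int_{\mathfrak F_a}f(\Xi),$$
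*where*
$$J_a=\frac{\prod_i|\nu_i|^{\beta-1}\prod_{i<k}|\nu_i^2-\nu_k^2|^\beta\,\prod_jy_j^{4/\beta-1}\prod_{j<k}(y_j^2-y_k^2)^{4/\beta}}{\prod_{i,j}(\nu_i^2+\theta^2y_j^2)^2}.$$
*The (ν, y)-integrals converge absolutely once the frame integral has been performed.*

The terms a < d are all the Efetov–Wegner terms. The term a = 0 is f(0).

### 2.5 Disordered wires

Let $P_\mu$ be the monic Jack polynomials with parameter θ, which is 1/α in [19]. A box in row i and column j has content $c(\square)=j-1-\theta(i-1)$. Put
$$[x]_\mu=\prod_{\square\in\mu}(x+c(\square)),\quad H_\mu=\prod_{\square\in\mu}(\mathrm{arm}+\theta\,\mathrm{leg}+1),\quad H'_\mu=\prod_{\square\in\mu}(\mathrm{arm}+\theta\,\mathrm{leg}+\theta).$$
For a finite complex sequence λ, put
$$\rho_i=s-\tfrac12-\theta(i-1),\qquad u_i=\lambda_i+\rho_i .$$
Write $P_\mu(x)=\sum_T\psi_T\prod_\square x_{T(\square)}$ as a sum over reverse tableaux. Okounkov's interpolation polynomial [18] is
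$$I_\mu(\lambda;s)=\sum_T\psi_T\prod_{\square\in\mu}\Big(u_{T(\square)}^2-\big(\rho_{T(\square)}+c(\square)\big)^2\Big).$$
Set $\gamma_{a,\mu}=0$ if $\mu_{a+1}>b$. Otherwise set
$$\gamma_{a,\mu}=\prod_{i\le a}\Gamma(\mu_i-\theta(i-1))^{-2}\prod_{\square\in\mu\text{ below row }a}c(\square)^{-2}.$$
For $\lambda\in\Sigma_a$ with at most M rows, set
$$\chi_M(\lambda)=\prod_{i\le a}\frac{|\Gamma(\theta M+\frac12+\mathrm i\nu_i)|^2}{\Gamma(\theta(M-i+1))\,\Gamma(\theta(M+i-1)+1)}\prod_{\square\in\lambda\text{ below row }a}\frac{\theta M+c(\square)}{\theta M-c(\square)},$$
and let $\chi_M=0$ otherwise. The contents here are negative and Γ is log-convex, so $0\le\chi_M\le1$. Also $\chi_M\to1$ pointwise as M → ∞.

In the DMPK model [24], the transmission eigenvalues of an M-channel wire are $T_j=1/(1+\zeta_j)$. The diffusion ζ(t) starts at 0 and has generator
$$\mathcal L=\sum_j\partial_j\,\zeta_j(1+\zeta_j)\partial_j+\beta\sum_{j\ne k}\frac{\zeta_j(1+\zeta_j)}{\zeta_j-\zeta_k}\partial_j .$$
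It is the radial part of Brownian motion on a symmetric space. The time t is 2/(βM + 2 − β) times the length of the wire in mean free paths.

**Theorem 3.** *For β ∈ {1, 2, 4}, all M ≥ 1, all t > 0 and every partition μ,*
$$\mathbb E\,P_\mu(T(t))=(-1)^{|\mu|}\sum_{a=0}^{|\mu|+1}\gamma_{a,\mu}\int_{\Sigma_a}e^{-tE(\lambda)}\chi_M(\lambda)\,I_\mu(\lambda;0)\,d\sigma_a(\lambda).$$
*The thick-wire limit M → ∞ exists and is given by replacing $\chi_M$ by 1.*

The conductance $g=\sum T_j$ satisfies $g^k=k!\sum_{|\mu|=k}P_\mu(T)/H_\mu$, so this gives all its moments. For large t the term a = 1, l = 0 dominates. In the thick-wire limit it yields, for k ≥ 1,
$$\mathbb E\,g^k\sim\frac{\pi^{3/2}\,\Gamma(\theta)\Gamma(\theta+1)}{2\,\Gamma(\theta+\frac12)^2}\,\frac{\Gamma(k-\frac12)^2}{\Gamma(k)^2}\;t^{-3/2}e^{-t/4}.$$

## 3. The spherical functions

In this section s is arbitrary unless stated otherwise. Put $Z=(Q_{++}-1)/2$ and $p_k=\beta^{-1}\operatorname{Str}_{V_+}Z^k$. On the body,
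$$p_k=\sum_{i\le d}z_i^k-\theta^{-1}\sum_{j\le d^\vee}\tilde z_j^k,\qquad z_i\ge0,\quad -1\le\tilde z_j\le0 .$$
Symmetric functions are evaluated on X through these power sums. In $\mathcal S=\mathbb C[[p_1,p_2,\dots]]$ define
$$F^s_\lambda=\sum_\mu\frac{H'_\mu}{H_\mu}\,\frac{I_\mu(\lambda;s)}{[s]_\mu^2}\,P_\mu .$$

We use three groups of known facts.

**(F1)** The polynomial $I_\mu$ is unchanged by appending zeros to λ. It is symmetric of degree |μ| in the $u_i^2$, with top part $P_\mu(u^2)$. It vanishes at partitions $\lambda\not\supseteq\mu$, and $I_\mu(\mu;s)\ne0$ for large s. See [18, Propositions 2.1–2.2], with h = s + θ − ½.

**(F2)** Suppose $d^\vee=0$ and λ is a partition with fewer than d rows. Then $F_\lambda^{\theta d}$ is the classical spherical function of the Grassmannian. This is [18, Proposition 2.3 and Remark 2.5], with both Jacobi parameters equal to θ − 1. Its Laplace eigenvalue is $I_{(1)}(\lambda;\theta d)$. By Harish-Chandra's formula [21], it is the normalized average of $\prod m_i^{\lambda_i}$ over frames.

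**(F3)** The Cauchy identity [19] reads
$$\exp\Big(\theta\sum_k p_k(x)p_k/k\Big)=\sum_\mu (H'_\mu/H_\mu)P_\mu(x)P_\mu .$$
The substitution $p_k\mapsto-\theta p_k$ sends the Jack polynomial $P_{\mu'}$ with parameter 1/θ to a multiple of $P_\mu$ [19]. If $\mu_{a+1}>b$, then $P_\mu$ vanishes at $p_k=\sum_{i\le a}x_i^k-\theta^{-1}\sum_{j\le b}\tilde x_j^k$ [20].

**Lemma 1.** *The Laplacian and the map $\Psi\mapsto\iint m^z\,\Psi(Q')$ act on 𝒮 through operators $\Delta^s$ and $\mathcal A^s_z$ that depend only on θ, s and z. Their matrix entries are entire in s. As meromorphic functions of s,*
$$\Delta^sF_\lambda^s=I_{(1)}(\lambda;s)F^s_\lambda,\qquad \mathcal A^s_{\lambda_1}F^{s-\theta}_{(\lambda_2,\lambda_3,\dots)}=\Gamma(s)^{-2}F^s_\lambda.\tag{3}$$
*For a partition κ, the series $F^s_\kappa$ equals the dual series $F^{\vee,\,-s/\theta}_{\kappa'}$ evaluated at $p_k^\vee=-\theta p_k$.*

*Proof.* Let f be a homogeneous polynomial of degree 2k on $V_+$. Compute $\int f\,\langle\xi,\xi\rangle^je^{-\langle\xi,\xi\rangle}d\xi$ for large j, once by scaling and once by radial integration. This gives Pizzetti's formula (compare [23]):
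$$\int f\,\delta(\langle\xi,\xi\rangle-1)\,d\xi=\frac1{\Gamma(s+k)}\int f\,e^{-\langle\xi,\xi\rangle}d\xi.\tag{4}$$
It also holds when d = 0, where the sphere is empty and both sides vanish.

Expand $m^z\Psi(Q')$ in Y = log Q. Each term is a polynomial in z, Y, ξ, η, given by a formula independent of V. By (4) and Wick's rule, its integral is a combination of products of supertraces of words in Y, Λ and the units of 𝔽.

Transposition and the relation YΛ = −ΛY show that all these supertraces vanish, except multiples of Str 1 = 4s and of $\operatorname{Str}Y^{2j}$. The latter are universal series in the $p_k$. This defines $\mathcal A_z^s$. It does not lower the order of a series. Its entries are polynomial in z, entire in s, and rational in s after multiplication by Γ(s)².

The same argument gives $\Delta^s$, with entries polynomial in s. Indeed, ΔΨ(Q) is the contraction of the Hessian of $\Psi(Q^{1/2}e^{Y'}Q^{1/2})$ at Y′ = 0 with the inverse metric. That tensor is built from the form, Λ and the units of 𝔽, independently of V.

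By (F2), the identities (3) hold for partitions λ and s = θd with d large. Here we use that $p_1,\dots,p_d$ are algebraically independent on X. After removing Γ(s)⁻², each coefficient is polynomial in λ and rational in s. Hence (3) holds identically.

Finally, parity reversal multiplies the metric by −θ, so $\Delta^s=-\theta\Delta^{\vee,-s/\theta}$. By (F3), the two series in the last assertion lie in the span of the $P_\mu$ with μ ⊆ κ. Both have constant term 1 and eigenvalue $2\sum_{\square\in\kappa}(s+c(\square))$. For generic s this eigenvalue is simple on that span, which has the eigenbasis $F_\mu^s$. So the two series agree. ∎

**Lemma 2.** *Let s = 0 and $\lambda\in\Sigma_a$. The series*
$$\sum_\mu\frac{H'_\mu}{H_\mu}\,\gamma_{a,\mu}\,I_\mu(\lambda;0)\,P_\mu\tag{5}$$
*vanishes on X if a > d. If a ≤ d, it is the Taylor series at o of $\varphi_\lambda$, and the following hold.*

1. *The function $\varphi_\lambda$ is real analytic on X, and $\Delta\varphi_\lambda=-E(\lambda)\varphi_\lambda$.*
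2. *For each U in the enveloping algebra of G there are C and k such that $|U\varphi_\lambda(Q)|\le C(1+|\lambda|)^k\|Q\|^k$ at all body points.*
3. *For fixed l, each body point has a complex neighbourhood on which the components of $\varphi_\lambda$ are holomorphic and $O(e^{\sum|\nu_i|})$.*

*Proof.* By (F1) and polynomiality in $\lambda_1,\dots,\lambda_a$, we have $I_\mu(\lambda;s)=0$ whenever $\mu_{a+1}>b$. Therefore (5) equals
$$\lim_{s\to0}F_\lambda^s\prod_{i=0}^{a-1}\Gamma(s-\theta i)^{-2}=\mathcal A^0_{\lambda_1}\mathcal A^{-\theta}_{\lambda_2}\cdots\mathcal A^{-\theta(a-1)}_{\lambda_a}F_\kappa^{-\theta a}.$$
If a > d, the spheres in step d + 1 are empty, so the result is zero on X. If a ≤ d, replace $F_\kappa^{-\theta a}$ by $F_l^{\vee,a}$ and apply (3) b more times. This gives (1).

The body of $m_i$ lies between $\|Q\|^{-1}$ and $\|Q\|$. The product $N_j=\tilde m_1\cdots\tilde m_j$ is a principal minor of the matrix obtained after the first a steps. Over ℍ we use the Moore determinant. Thus $N_j$ is polynomial in Q, the frame and the $m_i^{-1}$. Its body is a minor of the unitary matrix $Q_F$, so it has modulus at most 1. Moreover
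$$\prod_j\tilde m_j^{\,l_j}=\prod_jN_j^{\,l_j-l_{j+1}},\qquad l_{b+1}=0,$$
and these exponents are nonnegative integers.

The integrand of (1) is therefore analytic everywhere. The real parts of the $\lambda_i$ are fixed. Each derivative costs at most a factor $C(1+|\lambda|)$ times a power of ‖Q‖. Since $\mathfrak F_a$ is compact, assertions 2 and 3 follow.

The eigenvalue equation holds as a Taylor series by (3), because $I_{(1)}(\lambda;0)=-E(\lambda)$. It holds globally because the body of X is connected. ∎

## 4. An ordinary integral

Fix M and put $A=\rho_M$. For large real s and L > 0, consider Gustafson's weight
$$W_L(u)=\prod_{i=1}^M\frac{\Gamma(A\pm u_i)\,\Gamma(L\pm u_i)^2}{\Gamma(\pm2u_i)}\prod_{i<k}q(u_i\pm u_k),\qquad u\in\mathrm i\mathbb R^M .$$
Let ⟨·⟩ be the normalized average. The next lemma is a degeneration of a formula of Rains. We prove it directly with van Diejen's difference operator [22].

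**Lemma 3.** $\langle I_\mu\rangle=(-1)^{|\mu|}P_\mu(1^M)\,[s+L-\frac12]_\mu^2$.

*Proof.* Let $\mathbf 1_i$ be the i-th coordinate vector. On symmetric polynomials Ψ in the $u_i^2$, define
$$\mathcal D\Psi=\sum_{i}\sum_{\epsilon\in\{1,-1\}}\frac{(\epsilon u_i+A)(\epsilon u_i+L)^2}{2\epsilon u_i(2\epsilon u_i+1)}\prod_{k\ne i}\frac{(\epsilon u_i+\theta)^2-u_k^2}{u_i^2-u_k^2}\,\big(\Psi(u+\epsilon\mathbf 1_i)-\Psi(u)\big).$$
The poles cancel by symmetry. On top-degree terms, 𝒟 is multiplication by the degree in u².

As a function of $u_i$, the weight is proportional to $\Omega(u_i)\Omega(-u_i)$, where
$$\Omega(u)=\frac{\Gamma(A+u)\Gamma(L+u)^2}{\Gamma(2u)}\prod_{k\ne i}\frac{\Gamma(\theta+u\pm u_k)}{\Gamma(u\pm u_k)}.$$
The ε = 1 term times the weight is thus proportional to
$$\Omega(u_i+1)\,\Omega(-u_i)\,\big(\Psi(u+\mathbf 1_i)-\Psi(u)\big).$$
This function is holomorphic and exponentially decaying in the strip $-1\le\operatorname{Re}u_i\le0$, and it is odd under $u_i\mapsto-1-u_i$. Its integral vanishes. The case ε = −1 is symmetric, so ⟨𝒟Ψ⟩ = 0.

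At a partition, the coefficient of any shift that leaves the set of partitions is zero. Among partitions of size less than |μ|, the polynomial $\mathcal DI_\mu$ can therefore be nonzero only at those of the form μ − □. By (F1),
$$\mathcal DI_\mu=|\mu|I_\mu+\sum_\square k_{\mu,\square}\,\big(s+L-\tfrac12+c(\square)\big)^2I_{\mu-\square},$$
with $k_{\mu,\square}$ independent of L. By induction, $\langle I_\mu\rangle=k_\mu[s+L-\frac12]_\mu^2$ with $k_\mu$ independent of L.

Put $x_i=u_i^2/L^2$ and let L → ∞. On polynomials of bounded degree, 𝒟 tends to $\sum(x_i+1)\partial_{x_i}$. The average is the spectral projection for the simple eigenvalue 0, so it tends to evaluation at x = (−1, …, −1). Hence $k_\mu=P_\mu(-1,\dots,-1)$. ∎

Now take L = ½. Up to a constant, the weight is
$$W=\prod_iw(u_i)\Gamma(A\pm u_i)\prod_{i<k}q(u_i\pm u_k),\qquad w(u)=-u\tan\pi u=\frac{\Gamma(\frac12\pm u)^2}{4\pi\,\Gamma(\pm2u)}.$$
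Put $\mathcal J[\Psi]=\frac1{M!}\int_{\mathbb R^M}(\Psi W)(\mathrm i\nu)\,d\nu$. Lemma 3 becomes
$$\mathcal J[I_\mu]=(-1)^{|\mu|}P_\mu(1^M)\,[s]_\mu^2\;\mathcal J[1].\tag{6}$$

## 5. Continuation to superdimension zero

**Proposition 4.** *For all M and μ,*
$$(-1)^{|\mu|}P_\mu(1^M)=\sum_{a=0}^M\gamma_{a,\mu}\int_{\Sigma_a}\chi_M(\lambda)\,I_\mu(\lambda;0)\,d\sigma_a(\lambda).$$

*Proof.* Both sides vanish if μ has more than M rows. Otherwise we continue (6) to the left along a line Im s = const > 0, and then let s → 0.

**Step 1: the residues.** Fix a and a tail $\kappa=(\lambda_{a+1}\ge\dots\ge\lambda_M\ge0)$ of integers. This fixes $u_k=\lambda_k+\rho_k$ for k > a. Put
$$h_{a,\kappa}(u)=w(u)\,\Gamma(A\pm u)\prod_{k>a}q(u\pm u_k).$$
Define constants recursively by $R_{M,\emptyset}=1$ and
$$R_{a-1,(\lambda_a,\kappa)}=-4\pi R_{a,\kappa}\operatorname*{Res}_{u=\lambda_a+\rho_a}h_{a,\kappa}(u).$$
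We claim that, outside a discrete set of values of Re s, the continuation is
$$\mathcal J[\Psi]=\sum_{a=0}^M\ \sum_{\kappa:\ \operatorname{Re}u_{a+1}<0}\frac{R_{a,\kappa}}{a!}\int_{\mathbb R^a}\Psi\prod_{i\le a}h_{a,\kappa}(\mathrm i\nu_i)\prod_{i<k\le a}q(\mathrm i\nu_i\pm\mathrm i\nu_k)\,d\nu.\tag{7}$$
Here Ψ is evaluated at $(\mathrm i\nu,u_{a+1},\dots,u_M)$, and there is no condition on κ when a = M.

Write $h_{a,\kappa}(u)=w(u)h^+(u)h^+(-u)$. Telescoping gives, with $\lambda_{M+1}=0$,
$$h^+(u)=\frac{\Gamma(\rho_a+\lambda_{a+1}-u)}{\varpi(u)}\prod_{k>a}\frac{\Gamma(\theta-u_k-u)}{\Gamma(-u_k-u)},$$
where ϖ is a polynomial whose zeros have the form $u_k-j$ with j ≥ 1. So while the term (a, κ) is present, the only poles that can reach the imaginary axis are $u_a=\lambda_a+\rho_a$, with integer $\lambda_a\ge\lambda_{a+1}$, and their negatives. These poles are simple. They cross the axis at different points because Im s > 0.

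Indent the contours as such a pair crosses. The factors q are holomorphic near the contours and vanish when $u_i^2=u_k^2$. Hence at most one variable contributes a residue. There are a choices of that variable, and the two poles together contribute −4π times the residue at $u_a$. The result is exactly the new term $(a-1,(\lambda_a,\kappa))$. This proves (7).

**Step 2: the empty tail.** Let $s=\varepsilon(1+\mathrm i)$ with ε > 0 small. The condition in (7) becomes $\lambda_{a+1}\le b$. Thus the tails in (7) are those of $\Sigma_a$ that fit in M rows.

With $\alpha=\rho_a$ and $S=\theta M+\frac12-s$, telescoping gives
$$h_{a,\emptyset}(u)=w(u)\frac{\Gamma(\alpha\pm u)\,\Gamma(S\pm u)}{\Gamma(\theta-\alpha\pm u)},\qquad \frac{R_{a,\emptyset}}{R_{a-1,\emptyset}}=\frac{\Gamma(\theta)\,\Gamma(-2\alpha)\,\Gamma(\theta-2\alpha)}{\Gamma(\frac12\pm\alpha)^2\,\Gamma(S\pm\alpha)}.\tag{8}$$
Note that $\frac12+\alpha=s-\theta(a-1)$.

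**Step 3: adding boxes.** In this step put $\delta_s=\delta-s$ and
$$v_j=\theta y_j=\theta(l_j+a-\tfrac12)-j+1-s,$$
$$r(x)=\frac{(x+\theta-\frac12)(x+\frac12)}{(x-\theta+\frac12)(x-\frac12)},\qquad \tilde r(x)=\frac{(x+\frac\theta2-1)(x-\frac\theta2)}{(x-\frac\theta2+1)(x+\frac\theta2)} .$$
Then $r(x)=q(x+\frac12)/q(x-\frac12)$, and both r and $\tilde r$ are inverted by x ↦ −x.

Add a box to the tail in row k and column j, and let x = s + c(□). This moves $u_k$ from $x-\frac12$ to $x+\frac12$, and $v_j$ from $-x-\frac\theta2$ to $-x+\frac\theta2$. It multiplies $h_{a,\kappa}(u)$ by r(x ± u). Telescoping down each column gives
$$h_{a,\kappa}(u)=w(u)\,\frac{\Gamma(S\pm u)\,\Gamma(\theta-\frac12-\delta_s\pm u)}{\Gamma(\frac12+\delta_s\pm u)\,\prod_j\big[(v_j\pm\frac{\theta-1}2)^2-u^2\big]}.\tag{9}$$

It remains to compute $R_{a,\kappa}$. For nonreal s it is continuous in θ > 0, by the formula for $h^+$. We may therefore assume that θ is irrational, keeping a and b fixed.

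Up to the factor $(-4\pi)^{M-a}$, the constant $R_{a,\kappa}$ is the iterated residue of the weight in the variables $u_{a+1},\dots,u_M$ alone. Near the relevant point, this weight is a nonvanishing holomorphic function divided by M − a independent linear forms. Adding the box therefore multiplies $R_{a,\kappa}$ by the shift ratio of the weight,
$$\frac{A+x-\frac12}{A-x-\frac12}\cdot\frac{x+\frac12}{x-\frac12}\prod_{k'>a,\ k'\ne k}r(x\pm u_{k'}).\tag{10}$$

To pass from rows to columns, use the identity
$$\prod_{k'>a}r(z-u_{k'})=\frac{(z-A+\theta-\frac12)(z-A+\frac12)}{(z+\delta_s)(z+\delta_s+1-\theta)}\prod_{j'\le b}\tilde r(z+v_{j'}).\tag{11}$$
It holds for the empty tail by telescoping. Adding a box multiplies both sides by
$$\frac{\tau^2(\tau^2-(\theta-1)^2)}{(\tau^2-\theta^2)(\tau^2-1)},\qquad \tau=z-x,$$
so it holds for every tail.

Apply (11) at z = x and z = −x. At z = x, the factors indexed by k and j have poles with the same residue, and they cancel. At z = −x, those factors contribute $\frac{(2x-\theta)(2x-1)}{(2x+\theta)(2x+1)}$. Thus (10) equals
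$$\frac{\theta M-s+x}{\theta M-s-x}\cdot\frac{2x-\theta}{2x+\theta}\cdot\frac{(x-\delta_s)(x-\delta_s-1+\theta)}{(x+\delta_s)(x+\delta_s+1-\theta)}\prod_{j'\ne j}\tilde r(x\pm v_{j'}).$$
Since $x=-\theta(y_j+\frac12)$, everything after the first factor equals $D_s(y+\mathbf 1_j)/D_s(y)$, where
$$D_s(y)=\prod_j y_j\,\frac{\Gamma(y_j+\frac12+\frac{\delta_s}\theta)\,\Gamma(y_j-\frac12+\frac{\delta_s+1}\theta)}{\Gamma(y_j+\frac12-\frac{\delta_s}\theta)\,\Gamma(y_j+\frac32-\frac{\delta_s+1}\theta)}\prod_{j<k}\phi(y_j\pm y_k),\qquad \phi(y)=\frac{y\,\Gamma(y+\frac1\theta)}{\Gamma(y+1-\frac1\theta)}.$$
Hence
$$\frac{R_{a,\kappa}}{R_{a,\emptyset}}=\frac{D_s(y)}{D_s(y|_{l=0})}\prod_{\square\in\lambda\text{ below row }a}\frac{\theta M+c(\square)}{\theta M-2s-c(\square)}.\tag{12}$$
For θ = ½, 1, 2, the function $D_s$ tends to D as s → 0. When θ = 2 and $l_b=0$, the factor ½ arises from $y_b\Gamma(2y_b)$ with $y_b=-s/2$.

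**Step 4: the limit.** Divide (7) by $R_{0,\emptyset}$. By (8), (9) and (12), the density of the a-th term is $\prod_{i=0}^{a-1}\Gamma(s-\theta i)^{-2}$ times a density that tends to $\chi_M\,d\sigma_a$.

The convergence is dominated, since the factors $\Gamma(S\pm\mathrm i\nu_i)$ give uniform exponential decay. A pole approaches the contour only for θ = ½ and a even. It comes from $\Gamma(s\pm\mathrm i\nu)\,\nu\tanh\pi\nu$, which stays bounded along $s=\varepsilon(1+\mathrm i)$.

For Ψ = 1 only the term a = 0 survives, so $\mathcal J[1]/R_{0,\emptyset}\to1$. For $\Psi=I_\mu$, the terms with $\mu_{a+1}>b$ vanish identically. In the other terms,
$$[s]_\mu^{-2}\prod_{i=0}^{a-1}\Gamma(s-\theta i)^{-2}\to\gamma_{a,\mu}.$$
Dividing (6) by $[s]_\mu^2R_{0,\emptyset}$ and taking the limit proves the proposition. ∎

## 6. Proof of Theorem 1

For $T\in[0,1]^M$, put
$$\mathcal C_T(Q)=\prod_{j=1}^M\operatorname{Ber}(1+T_jZ)^{-1/2}.$$
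This function is real analytic on X. Indeed, the bosonic block of $1+T_jZ$ has body at least 1. The fermionic Schur complement enters through its determinant over $\mathbb F^\vee$, which is a polynomial. By (F3), the Taylor series at o is
$$\mathcal C_T=\sum_\mu(-1)^{|\mu|}\frac{H'_\mu}{H_\mu}P_\mu(T)\,P_\mu.\tag{13}$$

Let $B_M=\mathcal C_{(1,\dots,1)}$. We claim that on all of X,
$$B_M=\sum_{a=0}^d\int_{\Sigma_a}\chi_M(\lambda)\,\varphi_\lambda\,d\sigma_a(\lambda).\tag{14}$$
Only finitely many l occur, and $\chi_M$ is bounded by a polynomial times $e^{-\pi\sum|\nu_i|}$. By Lemma 2(3), the right side is real analytic and may be differentiated under the integral. By (5), (13) and Proposition 4, both sides have the same Taylor series. This proves (14).

The body of $B_M$ is $\prod(1+z_i)^{-\theta M}\prod(1+\tilde z_j)^M$. On compact sets away from o, all components of $B_M$ therefore tend to zero exponentially. Near o,
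$$B_M(e^Y)=\exp\big(-\tfrac{\theta M}4\,[(Y,Y)+O(Y^4)]\big).$$
Since sdim 𝔭 = 0, dilations preserve dY. Rescaling Y and applying dominated convergence to the components gives $\int fB_M\to f(o)$.

Integration by parts gives $E(\lambda)^N\hat f(\lambda)=\int((-\Delta)^Nf)\varphi_\lambda$. By Lemma 2(2), this is $O((1+|\lambda|)^k)$ with k independent of N. Hence $\hat f$ decreases rapidly.

Now integrate (14) against f and let M → ∞. Since $0\le\chi_M\le1$ and $\chi_M\to1$, dominated convergence gives the inversion formula. The assertion about $\mathcal H_t$ follows from that formula and Lemma 2. ∎

## 7. Proof of Theorem 2

We take the flat limit of (14). The term a = 0 is the constant 1, so let a ≥ 1.

**A vanishing property.** Let $\varphi^{(k)}_\lambda(Y)$ be the part of $\varphi_\lambda(e^Y)$ of degree k in Y. It is zero for k = 0. By (1), it is a polynomial of degree at most k in (ν, y). Since $\log m_i=\langle e_i,Ye_i\rangle+O(Y^2)$, and likewise for $\tilde m_j$, its part of degree k in (ν, y) is
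$$\Phi_k(\nu,y)=\frac1{k!}\int_{\mathfrak F_a}\big(\mathrm i(Y,\Xi)\big)^k .$$
Call a proper coordinate subspace *balanced* if it retains a′ of the variables ν and θa′ of the variables y. Necessarily a′ < a. We claim that $\Phi_k$ vanishes on balanced subspaces.

By (F1), $I_\mu$ is a polynomial in the sums $\sum_i(u_i^{2j}-\rho_i^{2j})$, with top part $P_\mu$. Summing box by box shows that the leading term of the j-th sum is
$$\sum_i(-\nu_i^2)^j-\theta^{-1}\sum_i(\theta y_i)^{2j}.$$
Moreover $\gamma_{a,\mu}\ne0$ forces $\mu_{a'+1}>\theta a'$. The claim now follows from (5) and (F3).

**A bound.** Arrange the ℓ = a + b numbers $1+|\nu_i|$ and $1+y_j$ as $x_1\ge\dots\ge x_\ell$, and put $x_{\ell+1}=1$. Suppose the j largest come from $a_j$ variables ν and $b_j$ variables y. Put $\delta_j=\theta a_j-b_j$.

In (2), the one-variable factors have degree 2θ − 1 − 4δ in ν and degree (2 + 4δ)/θ − 1 in y. The pair factors have degrees 4θ, 4/θ and −4. Bound each pair factor by the corresponding power of the larger variable. Adding the exponents shows that the density of $\sigma_a$ is at most
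$$C\prod_{j=1}^\ell x_j^{-1}\,(x_{j+1}/x_j)^{2\delta_j^2/\theta}.$$
Each nonzero exponent $2\delta_j^2/\theta$ is at least 1.

Let j be the last index in [0, ℓ) with $\delta_j=0$. The vanishing property gives $|\varphi_\lambda^{(k)}|\le Cx_{j+1}x_1^{k-1}$, coefficientwise in Y. The product of this bound with the density is at most
$$C\,x_1^{k-1}\,x_\ell^{\,1-2\delta^2/\theta}\prod_jx_j^{-1}.\tag{15}$$

**The limit.** Take the degree-k part of (14), multiply it by $(\theta M)^{-k/2}$, and rescale (ν, y) by $\sqrt{\theta M}$. The left side tends to the degree-k part of $e^{-(Y,Y)/4}$.

In the rescaled variables,
$$\chi_M\to e^{-\sum\nu_i^2-\theta\sum y_j^2}=e^{-(\Xi,\Xi)},$$
and $\chi_M$ decays faster than any given power, uniformly for large M. Both facts follow from the definition of $\chi_M$, using
$$\left|\frac{\Gamma(x+\mathrm i\nu)}{\Gamma(x)}\right|^2=\prod_{j\ge0}\Big(1+\frac{\nu^2}{(x+j)^2}\Big)^{-1},\qquad \frac{1-u}{1+u}\le e^{-2u}\quad(0\le u\le1).$$

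Since $x_\ell\le\prod x_j^{1/\ell}$, the bound (15) supplies an integrable majorant. The terms with δ ≠ 0 tend to zero. For δ = 0, the sums over l become integrals with density $C_aJ_a/(a!D(y^0))$.

Finally,
$$e^{-(Y,Y)/4}=\int_{\mathfrak p} e^{-(\Xi,\Xi)+\mathrm i(Y,\Xi)}d\Xi .$$
Comparing coefficients in Y proves the theorem when f is a polynomial times $e^{-(\Xi,\Xi)}$.

Such functions are dense in the Schwartz space. The frame integral maps Schwartz superfunctions continuously to Schwartz functions of (ν, y). By density, its values always vanish on balanced subspaces. Repeat the estimate leading to (15), now with $|\nu_i|$ and $y_j$ as the variables $x_j$. It shows that each term in the theorem converges absolutely and depends continuously on f. This completes the proof. ∎

## 8. Proof of Theorem 3

The link between the DMPK equation and the sigma model goes back to Brouwer and Frahm [7]. We use it in the form
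$$\Delta\,\mathcal C_T=\mathcal L\,\mathcal C_T\qquad(s=0).\tag{16}$$

To prove (16), first take $d^\vee=0$. The radial Laplacian is then
$$\sum_i\big(z_i(1+z_i)\partial_i^2+\theta(1+2z_i)\partial_i\big)+2\theta\sum_{i\ne k}\frac{z_i(1+z_i)}{z_i-z_k}\partial_i .$$
Apply Δ − 𝓛 to
$$\mathcal C_T\prod_jT_j^{\,s}=\prod_{i,j}(1+\zeta_j+z_i)^{-\theta}$$
and divide by this function. Each pair $(z_i,\zeta_j)$ contributes θ(1 − θ). Each triple with one z and two ζ's contributes θ². Each triple with two z's and one ζ contributes −θ². The total is
$$sM(\theta M-s+1-\theta).$$
After division by $\prod T_j^s$, the resulting identity is coefficientwise polynomial in s. It therefore holds for all s. Setting s = 0 and using analyticity gives (16).

By Dynkin's formula, (16) and (14), both sides of
$$\mathbb E\,\mathcal C_{T(t)}(Q)=\sum_{a=0}^d\int_{\Sigma_a}e^{-tE(\lambda)}\chi_M(\lambda)\,\varphi_\lambda(Q)\,d\sigma_a(\lambda)\tag{17}$$
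solve the heat equation on X with initial value $B_M$. All their derivatives grow at most polynomially in ‖Q‖, uniformly in t. For the left side this follows from the description of $\mathcal C_T$ in Section 6. For the right side it follows from Lemma 2(2).

Solutions in this class are unique. To see this, identify superfunctions with sections of the homogeneous bundle with fibre $\bigwedge\mathfrak p_{\rm odd}^*$ over the body. The operator Δ is invariant. Its second-order part is that of the ordinary Laplacian plus terms that raise the exterior degree. Rescaling the fibre metric degree by degree makes those extra terms arbitrarily small.

Let Ψ be the difference of two solutions, and let $\psi=e^{-c\,\mathrm{dist}(o,\cdot)}$ with c large. Integration by parts gives
$$\frac d{dt}\|\psi\Psi\|_{L^2}^2\le C\|\psi\Psi\|_{L^2}^2 .$$
So Ψ = 0, which proves (17).

Take d > |μ| and compare the coefficients of $P_\mu$ in (17), using (5) and (13). Since $\gamma_{a,\mu}=0$ for a > |μ| + 1, this gives the stated formula. The limit M → ∞ follows by dominated convergence. ∎

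In the same limit, (17) shows that the DMPK generating function converges to $\mathcal H_t$ for every number of replicas.
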